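# The dependence on dimension in integer projection, lattice-point counting and the Frobenius problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Theorems of Kannan, Barvinok–Woods and Nguyen–Pak show that $n$ integer variables can be projected out of a rational polyhedron in polynomial time when the dimension $d$ is fixed. We give an algorithm with running time $L^{2^n d^{O(1)}}$, where $L$ is the input length. It does not use the flatness theorem. Under the Satisfiability Hypothesis, the base $2$ in the exponent is optimal, and the Frobenius problem with $n$ coins has complexity $L^{2^{\Theta(n)}}$. We also prove that, with parameter $n$, the Frobenius problem is W[1]-hard and counting lattice points in a simplex is #W[1]-hard. So, unlike Lenstra's theorem, the theorems of Kannan and Barvinok have no fixed-parameter versions unless FPT = W[1]. Finally, the $k$-Frobenius problem with $k$ in the input is NP-hard for a fixed number of coins, which answers a question of Nguyen and Pak.

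## 1. Introduction

Throughout, $L$ is the binary length of the input and $\mathbb N=\{0,1,2,\dots\}$. For integer data $A,B,c$, put
$$Q=\{(y,x)\in\mathbb R^p\times\mathbb R^n: Ax+By\le c\},\qquad d=p+n,$$
$$S=\{y\in\mathbb Z^p:\ (y,x)\in Q\text{ for some }x\in\mathbb Z^n\}.$$
A *short generating function* for $S$ expresses $\sum_{y\in S}t^y$ as a rational linear combination of terms $t^a/\prod_j(1-t^{b_j})$.

Given positive integers $a=(a_1,\dots,a_n)$, called *coins*, the *denumerant* of $b$ is $\#\{x\in\mathbb N^n:a\cdot x=b\}$. It counts the lattice points in a simplex. If $\gcd(a)=1$, let $g_\kappa(a)$ be the largest integer whose denumerant is less than $\kappa$. The *Frobenius number* is $g(a)=g_1(a)$.

### 1.1 Previous results

**Feasibility.** Lenstra [Len] decides whether a polyhedron in $\mathbb R^n$ contains an integer point in time $f(n)L^{O(1)}$. Reis and Rothvoss [RR] achieve $f(n)=(\log 2n)^{O(n)}$ with randomization.

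**Counting.** Barvinok [Bar94] counts integer points in polynomial time for fixed $n$. The best known general bound is still $L^{O(n\log n)}$; see [D+].

**Projection.** Kannan [K90, K92] gave polynomial algorithms in fixed dimension for $\forall\exists$ sentences and for the Frobenius number. His bound for the latter is $L^{n^{O(n)}}$. Eisenbrand and Shmonin [ES] extended the $\forall\exists$ result to arbitrarily many real parameters. Barvinok and Woods [BW] compute a short generating function for $S$ when $Q$ is bounded, and Nguyen and Pak [NP18] removed the boundedness assumption. All these algorithms rest on applying the flatness theorem once in each dimension. We know of no published exponent better than $n^{O(n)}$. Bach et al. [BERW] discuss the doubly exponential cost of the $\forall\exists$ algorithms and give a pseudopolynomial alternative.

**Hardness.** With an unrestricted number of coins, the Frobenius problem is NP-hard [RA] and in fact $\Sigma_2^P$-complete [Mat, Rot]. To our knowledge, it was open whether the Frobenius number or the denumerant can be computed in time $f(n)L^{O(1)}$.

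### 1.2 New results

Our main theorem replaces the existential quantifier by signed counting.

**Theorem 1.** *In time $L^{2^nd^{O(1)}}$ one can compute signs $\varepsilon_j=\pm1$ and rational polyhedra $P_j\subseteq\mathbb R^p\times\mathbb R^{n_j}$, with $n_j\le n(n+1)2^n$ and with bounded fibers over $\mathbb R^p$, such that for every $y\in\mathbb Z^p$,*
$$\mathbf 1_S(y)=\sum_j\varepsilon_j\,\#\{w\in\mathbb Z^{n_j}:(y,w)\in P_j\}.\tag{1}$$

**Corollary 2.** *In time $L^{2^nd^{O(1)}}$ one can*

- *(a) compute a short generating function for $S$, provided $S\subseteq\mathbb N^p$ (the polyhedron $Q$ may be unbounded);*
- *(b) decide the sentence $\forall y\in Y\cap\mathbb Z^p\ \exists x\in\mathbb Z^n: Ax+By\le c$, for a given rational polyhedron $Y$.*

*The Frobenius number of $n$ coins can be computed in time $L^{2^nn^{O(1)}}$.*

Our lower bounds start from **$k$-SUM**: given finite nonempty sets $T_1,\dots,T_k\subset\mathbb Z$, are there $t_i\in T_i$ with $\sum t_i=0$? We use two standard facts about it.

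- It contains Subset Sum with $k$ items. So a CNF formula of length $N$ reduces to it with $k=O(N)$.
- The $j$-Clique problem, $j\geq3$, reduces to it parsimoniously with $k=\binom j2$. One chooses an edge for each pair of positions, and packs the equations saying that endpoints agree into the digits of one equation. Hence $k$-SUM is W[1]-hard and its counting version is #W[1]-hard; see [FG] for these classes.

The *Satisfiability Hypothesis* (SH) of Stearns and Hunt [SH] says that for no $\epsilon>0$ can satisfiability of CNF formulas of length $N$ be decided in time $O(2^{N^{1-\epsilon}})$. We do not assume the stronger Exponential Time Hypothesis, which recent preprints claim to refute; see [MIT].

**Theorem 3.** *The $k$-SUM problem, with $k$ part of the input, reduces in polynomial time to each of the following:*

- *(a) falsity of a sentence as in Corollary 2(b), with $p=1$ and $n=\log_2k+O(1)$;*
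- *(b) deciding whether $g(a)\ge\theta$, with $O(\log k)$ coins.*

Both problems are therefore W[1]-hard with parameter $n$, and the Frobenius problem is NP-hard with only $O(\log L)$ coins.

An $L^{O((2-\epsilon)^n)}$ algorithm for (a) would decide CNF formulas of length $N$ in time $2^{O(N^{\log_2(2-\epsilon)}\log N)}$. The same argument applies to (b). So under SH:

- $\forall\exists$ integer programming, for any fixed $p\ge1$, has complexity $L^{2^{(1+o(1))n}}$;
- the Frobenius problem has complexity $L^{2^{\Theta(n)}}$.

**Theorem 4.** *Computing the denumerant is #W[1]-hard, under Turing reductions, with the number of coins as parameter. More precisely, the solutions of a $k$-SUM instance can be counted in time $4^kL^{O(1)}$ from $4^k$ denumerants, each with $O(k)$ coins and of length $L^{O(1)}$.*

**Theorem 5.** *With $\kappa$ given in binary, deciding whether $g_\kappa(a)\ge\theta$ is NP-hard for $68$ coins.*

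Theorem 5 answers the question on the $k$-Frobenius problem in [NP21].

### 1.3 Methods and credit

For Theorem 1 we build a graph on certain locally deepest lattice points of each fiber of $Q$. The deepest one is adjacent to all the others, so the clique complex has Euler characteristic $1$ whenever the fiber contains a lattice point. The main step is to show that cliques have at most $(n+1)2^n$ vertices.

Several ingredients are borrowed. Parity and midpoints come from Doignon [Doi], dyadic slack cells from [CHKM], and the measure of depth from Vaidya's volumetric barrier [Vai]. Scarf and Woods [SW] used Euler characteristics of a different complex to describe projections.

In the lower bounds, storing data in a continued fraction is an idea of Nguyen and Pak [NP22]. Logarithmically many selector variables were used for doubly exponential lower bounds on other problems in [K+, JOP]. The use of quadratic congruences in Theorem 5 follows [NP21].

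## 2. The algorithm

Let $A$ have rows $a_1,\dots,a_m$. Inequalities and absolute values of vectors are coordinatewise. Call a quantity *small* if it is at most $L^{d^{O(1)}}$.

We use the following standard facts. The signs of $N\ge2$ rational affine functions cut $\mathbb R^d$ into $N^{O(d)}$ cells, which can be listed by solving $N^{O(d)}$ linear programs. Each cell contains a closed polyhedron with the same integer points: clear denominators and replace $f<0$ by $f\le-1$. So a Boolean combination of linear inequalities of small size can be replaced, in small time, by a disjoint union of polyhedra with the same integer points.

Define the *slack vector*
$$s(y,x)=c+\mathbf 1-Ax-By,$$
and write $Q_y=\{x:s(y,x)\ge\mathbf 1\}$. An integer point lies in $Q$ if and only if its slack vector is positive.

### 2.1 Bounding the slacks

Given an integer $U$, call $y\in\mathbb Z^p$ *admissible* if $s(y,x)\le U\mathbf 1$ for all $x\in Q_y$.

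**Lemma 6.** *It suffices to prove Theorem 1 when $A$ has rank $n$, an integer $U$ is part of the input, and (1) is required only for admissible $y$.*

*Proof.* For each maximal linearly independent set $I$ of rows of $A$, choose a rational affine map $f_I$ with $A_If_I(y)=(c-By)_I$. If $Q_y\neq\emptyset$, then some $f_I(y)$ lies in a minimal face of $Q_y$.

Let $\Delta\ge1$ be an integer of polynomial length bounding the absolute values of all minors of $A$. Put $\Delta'=1+n\Delta\max_i\|a_i\|_1$. Cut $\mathbb R^p$ into a small number of cells by comparing every $s_i(y,f_I(y))$ with $1$ and with $\Delta'$. Discard the cells on which $Q_y$ is empty. On each remaining cell, fix $f=f_I$ with $f(y)\in Q_y$ throughout the cell.

We apply the proximity theorem [CGST] with objective zero. It says that if $Q_y$ contains an integer point, then it contains one with $\|x-f(y)\|_\infty\le n\Delta$. Add these $2n$ inequalities to the system, clearing denominators. On the cell they imply every original inequality with $s_i(y,f(y))\ge\Delta'$, so delete those.

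The new system has length $L^{O(1)}$ and rank $n$. Over the cell it has the same integer projection as $Q$, and its slacks are bounded by a computable $U$ of polynomial length. Apply the special case to it and restrict the resulting polyhedra to the cell. Summing over cells gives (1). ∎

We now work in the setting of Lemma 6.

### 2.2 Types and representatives

The *type* of a point of $Q$ is the vector $\sigma$ of powers of two with $\sigma\le s<2\sigma$. Let $\Sigma$ be the set of types of real points with $\mathbf 1\le s\le U\mathbf 1$. It can be listed in small time, by comparing each $s_i$ with $U$ and with the powers of two up to $U$.

For $\sigma\in\Sigma$ define a Euclidean norm and a *depth*:
$$\|v\|_\sigma^2=\sum_i(a_iv/\sigma_i)^2=v^{\mathsf T}H_\sigma v,\qquad \Phi(\sigma)=(\det H_\sigma)^{-1/2}.$$
Fix a total order $\prec$ on $\Sigma$ such that $\Phi(\sigma)<\Phi(\tau)$ implies $\sigma\prec\tau$. We often use
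$$|Av|\le\|v\|_\sigma\,\sigma,\qquad\text{and}\qquad |Av|\le r\sigma\ \Longrightarrow\ \|v\|_\sigma\le mr.\tag{2}$$

For each $\sigma$, compute an LLL-reduced basis $v_1,\dots,v_n$ of $\mathbb Z^n$ for this norm [LLL]. The product of the basis lengths is at most $\gamma=2^{n^2}$ times the covolume. Cramer's rule and Hadamard's inequality then give
$$|t_j|\,\|v_j\|_\sigma\le\gamma\,\Big\|\sum_it_iv_i\Big\|_\sigma\qquad(t\in\mathbb R^n).\tag{3}$$

Call $v_j$ *short* if $\|v_j\|_\sigma<1/(2n)$, and let $V_\sigma$ be the real span of the short basis vectors. Let $w_j$ be the least positive integer multiple of $v_j$ of norm at least $1/(2n)$. Let $W_\sigma$ be the matrix with columns $w_j$, and put $\Lambda_\sigma=W_\sigma\mathbb Z^n\subseteq\mathbb Z^n$.

If $v_j$ is short then $\|w_j\|_\sigma<1/n$, and otherwise $w_j=v_j$. So $\mathbb Z^n+V_\sigma=\Lambda_\sigma+V_\sigma$, and rounding coordinates gives:

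**(P1)** Every point of $\mathbb Z^n+V_\sigma$ is within $\sigma$-distance $1/2$ of $\Lambda_\sigma$.

Put $\Lambda_\sigma(r)=\{W_\sigma t:t\in\mathbb Z^n,\ \|t\|_\infty\le2n\gamma r\}$. Inequality (3) also holds for the $w_j$, and gives:

**(P2)** Suppose $\|v\|_\sigma\le r$. If $v\in\Lambda_\sigma$, then $v\in\Lambda_\sigma(r)$. If $v\in\mathbb Z^n+V_\sigma$, then $v\in\Lambda_\sigma(r)+V_\sigma$.

None of these objects depends on $y$. Now fix an admissible $y$ and write $s(x)=s(y,x)$.

Call $\sigma\in\Sigma$ *occupied* if some $z\in\mathbb Z^n+V_\sigma$ satisfies $\sigma\le s(z)\le2\sigma$. In that case (P1) and (2) give a point $x\in\Lambda_\sigma$ with
$$\sigma/2\le s(x)\le3\sigma.\tag{4}$$
There are finitely many such points. Let $x_\sigma$ be the lexicographically first. It is an integer point of $Q_y$.

Conversely, the type of any integer point of $Q_y$ belongs to $\Sigma$ and is occupied. Thus $y\in S$ if and only if some type is occupied.

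### 2.3 The graph of peaks

Set
$$D=4\cdot16^nm,\qquad M=120\,nmD,\qquad R=10DM^n.$$
The next lemma says that a long step which loses little slack must increase the depth.

**Lemma 7.** *Let $\sigma$ be occupied. Suppose $z\in\mathbb Z^n$ satisfies $s(z)\ge\sigma/8$ and $\|z-x_\sigma\|_\sigma\ge D$. Then the type $\tau$ of $z$ is occupied, $\tau\ge\sigma/16$, and $\tau\succ\sigma$.*

*Proof.* The slack of $z$ is positive, so $z\in Q_y$ and $\tau$ is occupied. Also $\tau\ge s(z)/2\ge\sigma/16$, whence $\|\cdot\|_\tau\le16\|\cdot\|_\sigma$.

Put $v=z-x_\sigma$. Both slack vectors are positive, so $|Av|\le\max(2\tau,3\sigma)\le48\tau$. By (2), $\|v\|_\tau\le48m$.

Consider the identity map from $(\mathbb R^n,\|\cdot\|_\sigma)$ to $(\mathbb R^n,\|\cdot\|_\tau)$. Its singular values are at most $16$, and the least is at most $48m/D$. Their product is
$$\Phi(\sigma)/\Phi(\tau)\le16^{n-1}\cdot48m/D=3/4.\qquad∎$$

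Say that $\tau$ is *near* $\sigma$ if $\sigma/R\le\tau\le R\sigma$. An occupied type $\sigma$ is a *peak* if no occupied $\tau\succ\sigma$ is near $\sigma$. Let $G_y$ be the graph on the peaks in which $\sigma\prec\tau$ are adjacent when
$$x_\sigma\not\equiv x_\tau\pmod{2\mathbb Z^n}\qquad\text{or}\qquad\sigma\le5D\tau.\tag{5}$$

**Lemma 8.** *If $y\in S$, the largest occupied type $\tau$ is a peak adjacent to every other peak.*

*Proof.* Clearly $\tau$ is a peak. Let $\sigma$ be another peak with $x_\sigma\equiv x_\tau \pmod{2\mathbb Z^n}$. The midpoint $z$ of $x_\sigma$ and $x_\tau$ is integral, and $s(z)\ge\tau/4$. By Lemma 7 and the maximality of $\tau$, we have $\|z-x_\tau\|_\tau<D$. Hence $\|x_\sigma-x_\tau\|_\tau<2D$, and
$$\sigma\le2s(x_\sigma)\le2(3+2D)\tau\le5D\tau.\qquad∎$$

**Lemma 9.** *Every clique of $G_y$ has at most $(n+1)2^n$ vertices.*

*Proof.* Otherwise some clique contains peaks $\sigma^1\prec\dots\prec\sigma^{n+2}$ whose representatives $x^1,\dots,x^{n+2}$ are congruent modulo $2$. By (5), $\sigma^i\le5D\sigma^j$ whenever $i<j$.

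Choose $j$ such that $x^{j+1}$ lies in the affine hull of $x^1,\dots,x^j$. Write $\sigma=\sigma^j$ and $\|\cdot\|=\|\cdot\|_\sigma$. We will show that $\sigma$ is not a peak.

*The earlier points are close to $x^j$.* For $i\le j$ we have $0<s(x^i)\le15D\sigma$. So (2) gives
$$\|x^i-x^j\|\le15mD\qquad(i\le j).\tag{6}$$

*The next point is far from $x^j$.* The type $\sigma^{j+1}$ is not near the peak $\sigma$, although $\sigma^{j+1}\ge\sigma/R$. So some coordinate of $\sigma^{j+1}$ exceeds the same coordinate of $R\sigma$. By (2) and (4),
$$\rho:=\|x^{j+1}-x^j\|>R/2-3\ge4DM^n.$$

*A lattice step toward the next point.* The vector $e=2D(x^{j+1}-x^j)/\rho$ is a real linear combination of at most $n$ of the integer vectors in (6). By Dirichlet's approximation theorem, there is an integer $1\le q\le M^n$ such that $q$ times each coefficient is within $1/M$ of an integer. Rounding gives $v\in\mathbb Z^n$ with
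$$\|qe-v\|\le15nmD/M=1/8.$$

Since $\|qe\|=2Dq\le\rho/2$, the point $x^j+qe$ lies on the first half of the segment from $x^j$ to $x^{j+1}$. Its slack is therefore at least $s(x^j)/2\ge\sigma/4$. So the integer point $z=x^j+v$ satisfies
$$s(z)\ge\sigma/8,\qquad D\le\|v\|\le2DM^n+1.$$
By Lemma 7, its type $\tau$ is occupied and $\tau\succ\sigma$. Moreover
$$\sigma/16\le\tau\le s(z)\le(2DM^n+4)\sigma\le R\sigma.$$
Thus $\tau$ is near $\sigma$, a contradiction. ∎

If $y\notin S$, then $G_y$ has no vertices. If $y\in S$, adding or removing the vertex of Lemma 8 pairs the even cliques, including the empty one, with the odd cliques. In both cases,
$$\mathbf 1_S(y)=\sum_{\substack{C\text{ a clique of }G_y\\ 1\le|C|\le(n+1)2^n}}(-1)^{|C|-1}.\tag{7}$$

### 2.4 Describing peaks by inequalities

A *label* is a pair $\ell=(\sigma,\eta)$ with $\sigma\in\Sigma$ and $\eta\in\{0,1\}^n$.

**Lemma 10.** *For each label one can compute in small time a Boolean combination $\psi_\ell(y,t)$ of linear inequalities with the following property. For admissible $y$ and $t\in\mathbb Z^n$, it holds if and only if $\sigma$ is a peak and $x_\sigma=W_\sigma(\eta+2t)$.*

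*Proof.* Put $x=W_\sigma(\eta+2t)$, and require (4).

Two points satisfying (4) have $\sigma$-distance at most $3m$. By (P2), $x$ is the lexicographically first such point of $\Lambda_\sigma$ exactly when $x+u$ violates (4) for every lexicographically negative $u\in\Lambda_\sigma(3m)$. Require this too.

It remains to say that $\sigma$ is occupied and that no $\tau\succ\sigma$ near $\sigma$ is occupied. Let $\tau$ be any type near $\sigma$, possibly $\sigma$ itself. If $z$ witnesses that $\tau$ is occupied, then
$$z-x\in\mathbb Z^n+V_\tau,\qquad |A(z-x)|\le\max(2\tau,3\sigma)\le3R\tau.$$
By (2) and (P2), $\tau$ is therefore occupied if and only if
$$\bigvee_{u\in\Lambda_\tau(3mR)}\ \exists w\in V_\tau:\quad\tau\le s(y,x+u+w)\le2\tau.$$
The quantifier here is over a real vector space. By Farkas' lemma it can be eliminated using nonnegative combinations of at most $n+1$ of the $2m$ inequalities. This gives $(2m)^{O(n)}$ inequalities in $(y,t)$.

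Finally, $R\le2^{O(n^2)}m^{O(n)}$, so $|\Lambda_\tau(3mR)|\le2^{O(n^3)}m^{O(n^2)}$ is small. All coefficients have length $L^{O(1)}$. ∎

**Proof of Theorem 1.** Call a set of labels *compatible* if their types are distinct and any two labels $(\sigma,\eta),(\tau,\eta')$ with $\sigma\prec\tau$ satisfy
$$W_\sigma\eta\not\equiv W_\tau\eta'\pmod{2\mathbb Z^n}\qquad\text{or}\qquad\sigma\le5D\tau.$$
This condition does not involve $y$. Each peak determines its $\eta$ and $t$ uniquely, so (7) becomes
$$\mathbf 1_S(y)=\sum_{\substack{C\text{ compatible}\\1\le|C|\le(n+1)2^n}}(-1)^{|C|-1}\prod_{\ell\in C}\#\{t\in\mathbb Z^n:\psi_\ell(y,t)\}.$$

Replace each $\psi_\ell$ by a small disjoint union of polyhedra in $\mathbb R^d$, and expand the products. Each resulting term counts the integer tuples $(t_\ell)_{\ell\in C}$ in the fiber over $y$ of one polyhedron. These fibers are bounded, by (4) and because $A$ has rank $n$.

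Each polyhedron has a small description and at most $n(n+1)2^n$ auxiliary variables. The number of terms is at most a small quantity raised to the power $(n+1)2^n$. ∎

**Proof of Corollary 2.** We use Barvinok's algorithm in the following form [BP, Bar08]. Given a line-free rational polyhedron in $\mathbb R^h$ of description length $\mathcal L$, it computes in time $\mathcal L^{O(h\log h)}$ a short generating function for the integer points, with at most $h$ factors in each denominator.

(a) Add $y\ge0$ to each $P_j$, which preserves (1). Since the fibers are bounded, $P_j$ is now line-free and $\|w\|=O(1+\|y\|)$ on it. So $\sum t^yu^w$, taken over the integer points of $P_j$, converges for $t$ near $0$ and $u$ near $\mathbf 1$. Compute this series by Barvinok's algorithm. Here $\mathcal L$ is small and $h\log h\le2^nd^{O(1)}$.

Specialize to $u=\mathbf 1$ as in [BW]: substitute $u_i=e^{\lambda_i\theta}$ for a generic integer vector $\lambda$, and take the constant term in $\theta$. Each term produces at most $2^h$ terms, in time $2^{O(h)}$ times a polynomial in its length. Now sum with the signs $\varepsilon_j$.

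(b) Splitting into orthants and reflecting, assume $Y\subseteq\mathbb R_{\ge0}^p$. Add the condition $y\in Y$ to $Q$. Part (a) and Barvinok's algorithm give a short generating function for $(Y\cap\mathbb Z^p)\setminus S$. Substitute $t_i=e^{-\lambda_i\theta}$ with generic positive integers $\lambda_i$. As $\theta\downarrow0$, the value tends to the cardinality of this set, finite or infinite. The limit is read from the Laurent coefficients of order at most zero.

For the Frobenius number, apply (b) to $\forall y\ge u\ \exists x\ge0:a\cdot x=y$. Use binary search on $u$, with Schur's bound $g(a)<\max a_i^2$. ∎

## 3. Three constructions

Notation from Section 2 is no longer in use. A *bounded system* consists of $m$ integer linear inequalities in $v$ variables, together with an integer $U$ such that all integer solutions lie in $[0,U]^v$. The first lemma is the classical aggregation of equations.

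**Lemma 11.** *From a bounded system one can compute in polynomial time positive integers $a_1,\dots,a_{v+m+1}$ and $b$ with the following property. Taking the first $v$ coordinates is a bijection from $\{x\in\mathbb N^{v+m+1}:a\cdot x=b\}$ to the integer solutions of the system.*

*Proof.* Add slack variables to get equations $e_0(x)=\dots=e_{m-1}(x)=0$. Add one more variable and the equation $|x|=U'$. Here $|x|=\sum x_j$, and $U'\ge1$ is large enough to exclude no solution.

Let $\Delta\geq1$ bound the absolute values of the coefficients and constant terms of the $e_i$. Put $R=4\Delta(U'+2)$, and take the single equation
$$R^m(|x|-U')+\sum_{i<m}R^ie_i(x)=0.$$
It has the form $a\cdot x=b$ with $a$ and $b$ positive.

For $x\ge0$ the sum has absolute value less than $R^m(|x|+1)/(U'+2)$. If the integer $|x|$ differs from $U'$, the first term has absolute value at least that large. So every solution has $|x|=U'$. Then $|e_i(x)|<R$, and successive reduction modulo $R$ shows that every $e_i(x)$ vanishes. ∎

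The next lemma turns a universal quantifier into a Frobenius problem using four more coins.

**Lemma 12.** *Take a bounded system whose first variable $y$ satisfies $0\le y<Y$ at every integer solution. Let $N(y)$ be the number of integer solutions with first variable $y$, and let $\kappa\ge1$. One can compute in polynomial time a list of $v+m+5$ coins with gcd $1$, and an integer $\theta$, such that*
$$g_\kappa\ge\theta\iff N(y)<\kappa\text{ for some integer }0\le y<Y.$$

*Proof.* Apply Lemma 11 and multiply the equation $a\cdot x=b$ by $Y$. Now $Y$ and $b+1$ are coprime. Put $M=Y(b+1)$ and identify $\mathbb Z/M$ with $\mathbb Z/Y\times\mathbb Z/(b+1)$. Put $H=b+Y+\kappa$, and introduce the following generators.

| multiplicity | residue | cost |
|---|---|---|
| $x_1$ | $(1,a_1)$ | $Ha_1$ |
| $x_j$, $j>1$ | $(0,a_j)$ | $Ha_j$ |
| $u_1$ | $(0,1)$ | $H+1$ |
| $u_2$ | $(1,0)$ | $1$ |
| $u_3$ | $(0,0)$ | $1$ |

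A nonnegative integer combination has residue $(x_1+u_2,\ a\cdot x+u_1)$ and cost
$$H(a\cdot x+u_1)+u_1+u_2+u_3.$$
Let $c(r)$ count the combinations with residue $r$ and cost at most $Hb$.

- If $r=(y,b)$, then $a\cdot x+u_1\ge b$. The cost bound forces $u=0$ and $a\cdot x=b$. Hence $c(r)=N(y)$.
- If $r=(y,j)$ with $0\le j<b$, take $x=0$, $u_1=j$, $u_2=y$ and any $0\le u_3<\kappa$. The cost is at most $H(b-1)+b+Y+\kappa=Hb$. Hence $c(r)\ge\kappa$.

Put $K=Hb+1$ and $\theta=(K^2-1)M$. For each generator, of cost $w$ and residue $r\in[0,M)$, take the coin $wKM+r$. Take also the coin $M$. The residues generate $\mathbb Z/M$, so the coins have gcd $1$.

A combination of total cost $w$ uses at most $w$ generators, so its value lies in $[wKM,\ w(K+1)M]$. Thus the value is at most $\theta$ if $w\le Hb$, and at least $\theta+M$ otherwise. It follows that each integer $t\in[\theta,\theta+M)$ has denumerant exactly $c(t\bmod M)$.

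Adding $M$ to $t$ cannot decrease its denumerant. So $g_\kappa\ge\theta$ if and only if some $c(r)<\kappa$. ∎

### Storing a table in a continued fraction

Let $o_1,\dots,o_r$ be odd integers, $P$ a power of two, and $E\ge3$ an integer. Put $o_0=o_{r+1}=o_1$. For $1\le i\le r$, choose an integer $c_i\in[E,E+P)$ with $c_io_i\equiv o_{i-1}+o_{i+1}\pmod P$. Define
$$v_0=(1,0),\qquad v_1=(1,1),\qquad v_{i+1}=c_iv_i-v_{i-1},\qquad\lambda(u)=o_1u_1.$$
These vectors have polynomial bit length. By induction,
$$v_i\in\mathbb N^2,\qquad\det(v_i,v_{i+1})=1,\qquad\lambda(v_i)\equiv o_i\pmod P.\tag{8}$$

Put $\alpha(u)=\det(v_0,u)$, $\beta(u)=\det(u,v_{r+1})$ and $N=\det(v_0,v_{r+1})$. Write $\alpha_i=\alpha(v_i)$ and $\beta_i=\beta(v_i)$. The recurrence gives
$$\alpha_0=\beta_{r+1}=0,\qquad\alpha_1=\beta_r=1,\qquad\alpha_{i+1}\ge2\alpha_i,\qquad\beta_i\ge2\beta_{i+1}.\tag{9}$$
Also, for all $u,u'$,
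$$\alpha(u')\beta(u)-\alpha(u)\beta(u')=N\det(u,u').\tag{10}$$

Let $\mathcal C=\{u\in\mathbb Z^2:\alpha(u),\beta(u)\ge0\}\subseteq\mathbb N^2$. A nonzero element of $\mathcal C$ is *irreducible* if it is not a sum of two nonzero elements of $\mathcal C$.

**Lemma 13.** *The irreducible elements are exactly $v_0,\dots,v_{r+1}$.*

*Proof.* The ratios $\alpha_i/\beta_i$ increase from $0$ to $\infty$, and consecutive $v_i$ form lattice bases. So every element of $\mathcal C$ is a nonnegative integer combination of some pair $v_i,v_{i+1}$. Hence every irreducible element is one of the $v_i$.

If some $v_i$ were reducible, then $v_i-v_j\in\mathcal C\setminus\{0\}$ for some $j$. This is impossible, since $\alpha_j$ strictly increases with $j$ while $\beta_j$ strictly decreases. ∎

## 4. Proof of Theorem 3

**Normalizing the instance.** Pad with sets $\{0\}$ so that $k=2^\ell$. Add a common constant to all elements to make them nonnegative, which gives a target $\tau\ge0$.

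Choose $W$ larger than $\tau$ and larger than $k$ times every element. Add $W(k+1)^{i-1}$ to each element of $T_i$, and add $W\sum_{i=1}^k(k+1)^{i-1}$ to $\tau$. Any $k$ elements of $T=\bigcup T_i$ with sum $\tau$, repetitions allowed, must now include exactly one from each $T_i$. Finally, replace each element $t$ by $2t+1$, and $\tau$ by $2\tau+k$.

The question is now whether $\tau$ is a sum of $k$ elements of a set $T=\{o_1,\dots,o_r\}$ of positive odd integers. Choose a power of two $P>\max(\tau,k\max T)$. It suffices to decide the question modulo $P$.

**Good digits.** Apply the table construction with $E=3$. Let $F$ be a multiple of $P$ larger than every coordinate of every $v_i$, and put $B=F^2+1$.

Write a digit $z\in[0,B)$ as $z=u_1+Fu_2$ with $0\le u_1<F$. Call $z$ *good* if $u=(u_1,u_2)$ is an irreducible element of $\mathcal C$, and *bad* otherwise. We have $o_1z\equiv\lambda(u)\pmod P$. By (8) and Lemma 13, the residues $o_1z\bmod P$ of good digits are exactly the elements of $T$.

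Since $B\equiv1\pmod P$, an integer is congruent modulo $P$ to the sum of its base-$B$ digits. Therefore the instance has **no** solution if and only if:

> $(\ast)$ Every integer $X\in[0,B^k)$ with $o_1X\equiv\tau\pmod P$ has a bad digit among its $k$ base-$B$ digits.

These integers are $X=X_0+Py$ for $0\le y<Y$, with easily computed $X_0$ and $Y$. We take $y$ as the universal variable. It remains to express "$X$ has a bad digit" by an existential system.

**Expressing badness.** Restrict all variables to $[0,B^k]$. If $\delta$ is an affine function with nonnegative integer values, the implication "$\delta=0\Rightarrow f\le0$" is the single inequality $f\le K\delta$, for a constant $K$ of polynomial length. In particular, a disjunction of three systems can be written with three binary variables.

The digit encoding $u$ is bad exactly when one of the following holds:

1. $u=0$.
2. $\beta(u)\le-1$. (The condition $\alpha(u)=u_2\ge0$ is automatic.)
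3. There is an integer vector $u'$ such that both $u'$ and $u-u'$ satisfy $\alpha\ge0$, $\beta\ge0$ and $\alpha+\beta\ge1$.

Writing $q=Bq'+z$, we can therefore express "the last digit of $q$ is bad" with $O(1)$ existential variables and inequalities.

**Selecting a digit.** Let binary variables $e_0,\dots,e_{\ell-1}$ encode an index $i<k$. We enforce $q=\lfloor X/B^i\rfloor$ in one of two ways.

(a) For each $i<k$, impose $B^iq\le X\le B^iq+B^i-1$ conditionally on the vanishing of the Hamming distance from $e$ to the binary expansion of $i$. This distance is affine in $e$. The system has $\ell+O(1)$ existential variables and $O(k)$ inequalities, and the resulting $\forall\exists$ sentence is $(\ast)$. This proves (a).

(b) Put $q_0=X$. For $0\le j<\ell$, impose
$$e_j=0\Rightarrow q_{j+1}=q_j,\qquad e_j=1\Rightarrow q_{j+1}=\lfloor q_j/B^{2^j}\rfloor,$$
and take $q=q_\ell$. Together with $0\le y<Y$, this is a bounded system with $O(\log k)$ variables and $O(\log k)$ inequalities. Lemma 12 with $\kappa=1$ gives $O(\log k)$ coins such that $g\ge\theta$ exactly when $(\ast)$ fails. This proves (b).

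All constants have polynomial length, so both reductions run in polynomial time. ∎

## 5. Proof of Theorem 4

A counting problem has no quantifier with which to isolate irreducible vectors. Instead we use a weight that concentrates on their multiples, and whose lattice sums can be recovered from lattice-point counts.

In the table construction, define
$$\omega(u)=\left(\frac{N}{E\,\alpha(u)\beta(u)}\right)^2\qquad(u\in\mathbb Z^2),$$
with $\omega(u)=0$ when $\alpha(u)\beta(u)=0$. In particular, multiples of $v_0$ and $v_{r+1}$ have weight zero. All implied constants in this section are absolute.

**Lemma 14.**

- *(i) For $1\le i\le r$ and integers $j\ne0$, we have $\omega(jv_i)=j^{-4}\omega(v_i)$ and $(1-1/E)^2\le\omega(v_i)\le(1+P/E)^2$.*
- *(ii) The integer vectors that are not multiples of any of $v_0,\dots,v_{r+1}$ have total weight $O(r/E^2)$.*

*Proof.* (i) The first claim is homogeneity. By (10) and the recurrence,
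$$N=\alpha_{i+1}\beta_i-\alpha_i\beta_{i+1}=c_i\alpha_i\beta_i-\alpha_{i-1}\beta_i-\alpha_i\beta_{i+1}.$$
By (9), $N/(\alpha_i\beta_i)\in[c_i-1,c_i]$, which gives the second claim.

(ii) Let $u$ be such a vector, and write $\alpha=\alpha(u)$ and $\beta=\beta(u)$. Each $v_i$ is primitive, so $u$ is parallel to none of them. By (10), $|\alpha\beta_i-\beta\alpha_i|\ge N$ for all $i$.

Choose $0\le i\le r$ with
$$\alpha_i/\beta_i\le|\alpha/\beta|\le\alpha_{i+1}/\beta_{i+1}.$$
Then $2|\alpha|\beta_i\ge N$ and $2|\beta|\alpha_{i+1}\ge N$. By (9) and (10), also $\tfrac34\alpha_{i+1}\beta_i\le N\le\alpha_{i+1}\beta_i$. So the coordinates $X=\alpha/\alpha_{i+1}$ and $X'=\beta/\beta_i$ satisfy
$$|X|,|X'|\ge3/8,\qquad\omega(u)\le E^{-2}(XX')^{-2}.$$

In these coordinates the basis $v_{i+1},v_i$ has the form $(1,\delta),(\delta',1)$ with $0\le\delta,\delta'\le1/2$. Hence distinct lattice points are at least $1/2$ apart in the maximum norm. Comparison with $\sum_{a,b\ge1}(ab)^{-2}$ shows that the vectors assigned to $i$ have total weight $O(E^{-2})$. Sum over $i$. ∎

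**Encoding the instance.** Take a $k$-SUM instance with $\nu$ solutions, and let $r=\max|T_i|$. Put
$$J=Ck(3r)^k,\qquad W=2J+1,$$
where $C$ is a large absolute integer constant. Assume first that $k$ is even. Define
$$h_i=W^{i-1}\ \ (i<k),\qquad h_k=-\sum_{i<k}h_i,\qquad o_i(t)=h_i+2W^{k-1}t\ \ (t\in T_i).$$
All the $o_i(t)$ are odd. For $0<|j_i|\le J$ and $t_i\in T_i$,
$$\sum_ij_io_i(t_i)=\sum_{i<k}(j_i-j_k)W^{i-1}+2W^{k-1}\sum_ij_it_i.$$
Since $|j_i-j_k|<W$, this vanishes exactly when all the $j_i$ are equal and $\sum t_i=0$. Choose a power of two $P>kJ\max|o_i(t)|$. Then
$$\sum_ij_io_i(t_i)\equiv0\pmod P\iff j_1=\dots=j_k\ \text{ and }\ \sum_it_i=0.\tag{11}$$

Put $E=PJ$, and apply the table construction to each list $(o_i(t))_{t\in T_i}$. Write $\lambda_i,\omega_i,N_i$ for the resulting data, and $v_{i,t}$ for the vector storing $o_i(t)$. Let $\Gamma_0$ be the lattice of tuples $(u^1,\dots,u^k)\in(\mathbb Z^2)^k$ with $\sum_i\lambda_i(u^i)\equiv0\pmod P$. Define
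$$\Theta=\sum_{(u^1,\dots,u^k)\in\Gamma_0}\ \prod_i\omega_i(u^i).$$

**The sum $\Theta$ determines $\nu$.** Call $u^i$ *principal* if $u^i=jv_{i,t}$ with $t\in T_i$ and $0<|j|\le J$. By Lemma 14 and $2\zeta(4)<3$, each $\omega_i$ has total weight at most $3r$. The nonprincipal vectors carry weight $O(r/J)$. So tuples with a nonprincipal entry contribute $O(k(3r)^k/J)$ to $\Theta$.

By (8) and (11), the remaining tuples in $\Gamma_0$ are exactly $(jv_{1,t_1},\dots,jv_{k,t_k})$, where $(t_i)$ is a solution and $0<|j|\le J$. Each has weight $j^{-4k}(1+O(k/J))$. Since $\nu\le r^k$,
$$\Theta=2\zeta(4k)\,\nu+O\big(k(3r)^k/J\big).$$
For large $C$, it follows that $\nu$ is the integer nearest to $\Theta/(2\zeta(4k))$.

**Denumerants determine $\Theta$.** Let $\Gamma\subseteq\mathbb Z^{2k}$ be the image of $\Gamma_0$ under the maps $(\alpha,\beta)$ of the $k$ tables. It has full rank. A basis of $\Gamma$ and its index $q$ in $\mathbb Z^{2k}$ can be computed in polynomial time. We have
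$$\Theta=Z\prod_i(N_i/E)^2,\qquad Z=\sum_{\substack{\xi\in\Gamma\\\text{all }\xi_l\ne0}}\ \prod_{l=1}^{2k}\xi_l^{-2}.$$

Let $\mathcal H$ be the set of $h\in\{0,\dots,q-1\}^{2k}$ with $h\cdot\xi\equiv0\pmod q$ for all $\xi\in\Gamma$. These vectors index the $q$ characters of $\mathbb Z^{2k}/\Gamma$. We use the absolutely convergent series
$$\sum_{\xi\in\mathbb Z\setminus\{0\}}\frac{e^{2\pi\mathrm i\xi x}}{\xi^2}=\frac{\pi^2}{3}\big(1-6x(1-x)\big)\qquad(0\le x\le1).$$
Multiply these series at $x=h_l/q$ and average over $h\in\mathcal H$. Orthogonality of characters gives
$$Z=\frac1q\Big(\frac{\pi^2}3\Big)^{2k}\sum_{I\subseteq\{1,\dots,2k\}}\Big(\frac{-6}{q^2}\Big)^{|I|}\ \sum_{h\in\mathcal H}\prod_{l\in I}h_l(q-h_l).$$

Let $\xi^1,\dots,\xi^{2k}$ be the basis vectors of $\Gamma$ with entries reduced to $[0,q)$. The innermost sum is the number of integer solutions $(h,z,f,f')$ of
$$0\le h_l<q,\quad h\cdot\xi^l=qz_l\quad(1\le l\le2k),$$
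$$1\le f_l\le h_l,\quad1\le f_l'\le q-h_l\quad(l\in I).$$
This is a bounded system of polynomial length with $O(k)$ variables and inequalities. By Lemma 11, its number of solutions is a denumerant with $O(k)$ coins.

The rational number $\zeta(4k)/\pi^{4k}$ is computable in time polynomial in $k$. So these $4^k$ denumerants give $\Theta/(2\zeta(4k))$ exactly, and hence give $\nu$.

**Odd $k$.** Parity was used only to make the $o_i(t)$ invertible modulo $P$. For odd $k\ge3$ (the case $k=1$ is trivial), keep the same $o_i(t)$. They are nonzero, because $0<|h_i|<2W^{k-1}$. Take instead
$$P=1+kJ\prod_{i,t}|o_i(t)|.$$
This modulus has polynomial length, exceeds $kJ\max|o_i(t)|$, and is coprime to every $o_i(t)$. So the $c_i$ of the table construction exist, and the proof is unchanged. ∎

## 6. Proof of Theorem 5

Manders and Adleman [MA] proved the following problem NP-complete: given integers $0\le a<b$ and $c\ge1$, is there an integer $1\le u\le c$ with $u^2\equiv a\pmod b$? Equivalently, is $u^2=a+bv$ for some integers $1\le u\le c$ and $0\le v\le c^2$?

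Encode the pairs $(u,v)$ in this range by $y=u-1+cv$, so that $0\le y<Y=c(c^2+1)$. Write $q=a+bv$, and let $z$ be the constant $a+bc^2$. Then
$$(u^2-q)^2+2z^4=u^4+q^2+(2z^2-2q)u^2+\big(2z^2(z-u)\big)(z+u).$$
The right side is a sum of four products of affine forms $\ell_{ij}(u,v)$. There are eleven factors in all, and each is nonnegative on our range.

Introduce integer variables $e_1,\dots,e_4\ge0$ with sum $1$. For each factor $\ell_{ij}$ of the $i$-th product, introduce a variable $w_{ij}$ with
$$e_i\le w_{ij}\le\ell_{ij}(u,v),\qquad w_{ij}\le Ue_i,$$
where $U$ bounds all the forms. If $e_i=0$, then $w_{ij}=0$. If $e_i=1$, then $w_{ij}$ has $\ell_{ij}(u,v)$ possible values. So the number of solutions with a given $y$ is
$$N(y)=(u^2-a-bv)^2+2z^4.$$

The congruence is therefore solvable exactly when $N(y)<\kappa:=2z^4+1$ for some $y$. The system has $18$ variables and $45$ inequalities, counting each equation twice. Lemma 12 gives an equivalent instance with $68$ coins. ∎

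## 7. What remains open

Theorem 1 and all the reductions are unconditional, while the optimality statements assume SH. For the Frobenius problem, the exponent lies between $2^{\delta n}$, for some $\delta>0$, and $2^nn^{O(1)}$. We have not determined the best base. For counting, Theorem 4 shows that the exponent must be unbounded unless FPT = W[1], but it does not determine the rate of growth.

## References

- [Bar94] A. Barvinok, A polynomial time algorithm for counting integral points in polyhedra when the dimension is fixed, *Math. Oper. Res.* 19 (1994).
- [Bar08] A. Barvinok, *Integer Points in Polyhedra*, EMS, 2008.
- [BERW] E. Bach, F. Eisenbrand, T. Rothvoss, R. Weismantel, Forall-exist statements in pseudopolynomial time, arXiv:2311.07214.
- [BP] A. Barvinok, J. Pommersheim, An algorithmic theory of lattice points in polyhedra, in *New Perspectives in Algebraic Combinatorics*, 1999.
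- [BW] A. Barvinok, K. Woods, Short rational generating functions for lattice point problems, *J. Amer. Math. Soc.* 16 (2003).
- [CGST] W. Cook, A. Gerards, A. Schrijver, É. Tardos, Sensitivity theorems in integer linear programming, *Math. Programming* 34 (1986).
- [CHKM] W. Cook, M. Hartmann, R. Kannan, C. McDiarmid, On integer points in polyhedra, *Combinatorica* 12 (1992).
- [D+] D. Dadush, A. Dürr, T. Hamm, J. Schmidt, K. Węgrzycki, A simple algorithm for counting solutions to integer programs, arXiv:2610.19200.
- [Doi] J.-P. Doignon, Convexity in cristallographical lattices, *J. Geom.* 3 (1973).
- [ES] F. Eisenbrand, G. Shmonin, Parametric integer programming in fixed dimension, *Math. Oper. Res.* 33 (2008).
- [FG] J. Flum, M. Grohe, *Parameterized Complexity Theory*, Springer, 2006.
- [JOP] K. Jansen, F. Ohnesorge, L. Pirotton, A tight double-exponential lower bound for high-multiplicity bin packing, preprint, 2025.
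- [K90] R. Kannan, Test sets for integer programs, ∀∃ sentences, in *Polyhedral Combinatorics*, AMS, 1990.
- [K92] R. Kannan, Lattice translates of a polytope and the Frobenius problem, *Combinatorica* 12 (1992).
- [K+] Ł. Kowalik, A. Lassota, K. Majewski, M. Pilipczuk, M. Sokołowski, Detecting points in integer cones of polytopes is double-exponentially hard, *SOSA* 2024.
- [Len] H. W. Lenstra, Integer programming with a fixed number of variables, *Math. Oper. Res.* 8 (1983).
- [LLL] A. K. Lenstra, H. W. Lenstra, L. Lovász, Factoring polynomials with rational coefficients, *Math. Ann.* 261 (1982).
- [MA] K. Manders, L. Adleman, NP-complete decision problems for binary quadratics, *J. Comput. System Sci.* 16 (1978).
- [Mat] S. Matsubara, The computational complexity of the Frobenius problem, arXiv:1602.05657.
- [MIT] MIT Hardness Group et al., ETH is dead, long live SH, arXiv:2611.02650.
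- [NP18] D. Nguyen, I. Pak, Enumerating projections of integer points in unbounded polyhedra, *SIAM J. Discrete Math.* 32 (2018).
- [NP21] D. Nguyen, I. Pak, On the number of integer points in translated and expanded polyhedra, *Discrete Comput. Geom.* (2021); arXiv:1805.03685.
- [NP22] D. Nguyen, I. Pak, Short Presburger arithmetic is hard, *SIAM J. Comput.* 51 (2022).
- [RA] J. L. Ramírez Alfonsín, Complexity of the Frobenius problem, *Combinatorica* 16 (1996).
- [Rot] T. Rothvoss, A note on the $\Sigma_2^P$-completeness of the Frobenius number, arXiv:2608.30036.
- [RR] V. Reis, T. Rothvoss, The subspace flatness conjecture and faster integer programming, *FOCS* 2023.
- [SH] R. Stearns, H. Hunt, Power indices and easier hard problems, *Math. Systems Theory* 23 (1990).
- [SW] H. Scarf, K. Woods, Neighborhood complexes and generating functions for affine semigroups, *Discrete Comput. Geom.* 35 (2006).
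- [Vai] P. Vaidya, A new algorithm for minimizing convex functions over convex sets, *Math. Programming* 73 (1996).
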